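\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb,latexsym}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{question}{Question}
\newtheorem*{notation}{Notation}
\theoremstyle{definition}
\newtheorem*{defin}{Definition}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\cp}{cap}
\newcommand\rr{\mathbb{R}}
\newcommand\hh{\mathcal{H}}
\newcommand\loc{\mathrm{loc}}

\begin{document}

\title[Singular sets in the positive mass theorem]{Sharp size conditions on the singular set in the positive mass theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how large a singular set the positive mass theorem can tolerate in several regularity classes. Let $g$ be an asymptotically flat metric on $M^n$ that is $C^2$ with nonnegative scalar curvature away from a compact set $S$. We prove the positive mass theorem, with rigidity, when $g\in C^{0,\alpha}$ and $\hh^{n-2+\alpha}(S)=0$, and when $g$ is continuous and $S$ has Hausdorff dimension less than $n-2$. We also prove it for continuous $W^{1,p}$ metrics of nonnegative distributional scalar curvature, for every $p>2$. Examples show that these conditions are sharp. In particular, the theorem fails for a continuous $W^{1,2}$ metric with $\hh^{n-2}(S)=0$. It also fails for $L^\infty$ metrics whose singular sets have dimension arbitrarily close to $n-3+\frac2n$, which settles a problem of M.~Khuri, J.~Wang, and J.~Wang.
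\end{abstract}

\maketitle

\section{Introduction}

If a metric has nonnegative scalar curvature only away from a closed set $S$, one would like to know whether $S$ can conceal any negative curvature. The positive mass theorem gives a concrete test of this. The model for a satisfactory answer is L.~Carleson's theorem \cite{Carleson} that, for $0<\alpha<1$, a compact subset of $\rr^n$ is removable for $C^{0,\alpha}$ harmonic functions exactly when its Hausdorff measure $\hh^{n-2+\alpha}$ vanishes.

Following P.~Miao's work on corners along a hypersurface \cite{Miao}, D.~Lee \cite{Lee} showed that the mass is nonnegative if the metric is Lipschitz, has bounded $C^2$ norm off $S$, and $S$ has zero $n/2$-dimensional lower Minkowski content. He conjectured that $n/2$ could be raised to $n-1$. The strongest later results of this kind that we know of are due to W.~Jiang, W.~Sheng, and H.~Zhang \cite{JSZ}, to M.-C.~Lee and L.-F.~Tam \cite{LT}, and to M.~Khuri, J.~Wang, and J.~Wang \cite{KWW}. They are, in that order, the three parts of the next theorem.

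\begin{thm}\label{known}
Let $g$ be a complete asymptotically flat metric on $M^n$ that is smooth with nonnegative scalar curvature away from a compact set $S$. Every end has nonnegative mass in each of the following cases.
\begin{enumerate}
\item $g$ is Lipschitz and $\hh^{n-1}(S)=0$; or $g\in C^0\cap W^{1,p}_\loc$ with $n\le p<\infty$ and $\hh^{n-\frac{p}{p-1}}(S)<\infty$.
\item $g$ is continuous and $S$ has upper Minkowski dimension less than $n-2$.
\item $g$ is an $L^\infty$ metric and $S$ has Minkowski (or Hausdorff) dimension less than $n-3+\frac2n$.
\end{enumerate}
\end{thm}

In these results, a singular set of dimension $n-2$ or more is allowed only if $\partial g$ is locally in $L^n$. We show that a modulus of continuity can take the place of the derivative, and that the resulting condition is Carleson's.

\begin{thm}\label{maintheorem}
Let $g$ be a complete asymptotically flat continuous metric on $M^n$, $n\ge3$.\footnote{We use the smooth positive mass theorem on $M$, recalled in Section \ref{definitions}. A reader who prefers to rely only on its classical cases should assume in Theorems \ref{maintheorem} and \ref{w1p} that $n<8$ or $M$ is spin.} Suppose that $g$ is $C^2_\loc$ with nonnegative scalar curvature away from a compact set $S$, and that one of the following holds.
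\begin{enumerate}
\item[(a)] $g\in C^{0,\alpha}_\loc$ for some $0<\alpha\le1$, and $\hh^{n-2+\alpha}(S)=0$. More generally, $g$ has a Dini modulus of continuity $\omega$, and $S$ has zero Hausdorff measure for the gauge $r^{n-2}\omega(r)$.
\item[(b)] $S$ has Hausdorff dimension less than $n-2$.
\end{enumerate}
Then every end has nonnegative mass. If some end has zero mass, then $(M,g)$ is isometric to Euclidean space as a metric space.
\end{thm}

The case $\alpha=1$, which contains the main theorem and the conjecture of \cite{Lee}, is essentially the Lipschitz case of \cite{JSZ}. For Sobolev metrics we can dispense with the singular set altogether.

\begin{thm}\label{w1p}
Let $2<p<\infty$, and let $g\in C^0\cap W^{1,p}_\loc$ be a complete asymptotically flat metric on $M^n$, $n\ge3$. If $g$ has nonnegative distributional scalar curvature, then the conclusions of Theorem \ref{maintheorem} hold. In particular, they hold if $g$ is $C^2_\loc$ with nonnegative scalar curvature away from a compact set of zero $\frac{p}{p-1}$-capacity. Both statements remain true for $p=2$ if $g$ has a Dini modulus of continuity.
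\end{thm}

For $p\ge n$, the distributional positive mass theorem is due to D.~Lee and P.~LeFloch \cite{LL} in the spin case, and to E.~Hafemann \cite{Haf} and M.-C.~Lee, F.~Litzinger, and M.~Simon \cite{LLS} without spin. The last paper does not need continuity. When $n=3$, our statement for $p=2$ follows for one-ended manifolds from recent work of LeFloch \cite{LeFloch}, which also allows weaker asymptotics and some discontinuous metrics. The main point of Theorem \ref{w1p} is that the critical exponent for continuous metrics is $2$ in every dimension.

The next theorem shows that the thresholds above cannot be moved.

\begin{thm}\label{examples}
Let $n\ge3$. In each of the following situations there is a complete asymptotically flat metric $g$ on $\rr^n$ that has negative mass and is smooth and scalar-flat away from the compact set $S$.
\begin{enumerate}
\item[(a)] $S$ is any compact set with $\hh^{n-2+\alpha}(S)>0$, where $0<\alpha<1$, and $g\in C^{0,\alpha}$.
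\item[(b)] $S$ is any compact set of positive $\frac p{p-1}$-capacity, where $2<p<\infty$, and $g\in C^0\cap W^{1,p}_\loc$.
\item[(c)] $S$ is a certain Cantor set with $\hh^{n-2}(S)=0$. The metric $g$ lies in $C^0\cap W^{1,2}_\loc$, has modulus of continuity $O(1/\log\frac1r)$, and has zero distributional scalar curvature on all of $\rr^n$.
\item[(d)] Given $\epsilon>0$, $S$ is a certain Cantor set of upper Minkowski dimension less than $n-3+\frac2n+\epsilon$, and $g$ is an $L^\infty$ metric.
\end{enumerate}
\end{thm}

By (a) and (b), our theorems characterize the compact subsets of $\rr^n$ that are removable for the positive mass theorem in the classes $C^{0,\alpha}$, $0<\alpha<1$, and $C^0\cap W^{1,p}$, $2<p<\infty$. These two parts are quick consequences of classical potential theory. Parts (c) and (d) have no linear counterpart, since a set with $\hh^{n-2}(S)=0$ is removable for bounded harmonic functions. Part (c) shows that the Dini hypotheses cannot be dropped, and that Theorems \ref{maintheorem}(b) and \ref{w1p} fail at their endpoints. The authors of \cite{KWW} observe that the critical codimension for $L^\infty$ metrics lies between $2$ and $3-\frac2n$, and they leave its value as an open problem. By part (d), it is $3-\frac2n$.

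We do not decide what happens exactly at that codimension.

\begin{question}
Does Theorem \ref{known}(3) still hold if one assumes only that $\hh^{n-3+2/n}(S)$ is finite?
\end{question}

\section{Definitions}\label{definitions}

Manifolds are smooth, connected, and without boundary. An \emph{$L^\infty$ metric} is a measurable metric that is uniformly equivalent to a complete smooth one.

\begin{defin}
A metric $g$ on $M^n$ is \emph{asymptotically flat} if, outside a compact set, $M$ consists of finitely many ends, each identified with the exterior of a ball in $\rr^n$, on which $g$ is $C^2$ and
\begin{equation}\label{AF}
|g-\delta|+|x||\partial g|+|x|^2|\partial^2g|\le C|x|^{-\sigma},\qquad |R_g|\le C|x|^{-\tau}
\end{equation}
for some $\sigma>\frac{n-2}2$ and $\tau>n$. Here $R_g$ is the scalar curvature. We may assume that $\tau\le2\sigma+2$. The \emph{mass} of an end is
\[ m=c_n\lim_{\rho\to\infty}\int_{|x|=\rho}(g_{ij,i}-g_{ii,j})\frac{x^j}{|x|},\qquad c_n=\frac1{2(n-1)|\mathbb S^{n-1}|}.\]
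\end{defin}

The \emph{smooth positive mass theorem} says that each end of a smooth complete asymptotically flat manifold with $R_g\ge0$ has $m\ge0$, with equality only for Euclidean space. It is due to Schoen and Yau \cite{SY,Schoen} for $n<8$ and to Witten \cite{Witten} for spin manifolds. For all dimensions, see \cite{SY2,BW}; the form stated here is also the case $S=\emptyset$ of \cite[Theorem 1.1]{KWW}.

\begin{defin}
A \emph{modulus of continuity} is a continuous, concave, nondecreasing function $\omega$ on $[0,\infty)$ that vanishes exactly at $0$. It is \emph{Dini} if $\int_0^1\omega(r)\frac{dr}r<\infty$. A metric has modulus $\omega$ if $|g_{ij}(x)-g_{ij}(y)|\le C\omega(|x-y|)$ on compact subsets of charts. A compact set has \emph{zero Hausdorff measure for the gauge} $\phi$ if it has finite covers by open balls of radii $r_i$ with $\max r_i$ and $\sum\phi(r_i)$ arbitrarily small.
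\end{defin}

Every continuous asymptotically flat metric has some modulus. Replacing $\omega(r)$ by the comparable function $\frac1r\int_0^r\omega$, we may assume that $\omega$ is $C^1$ on $(0,\infty)$.

\begin{defin}
In a chart, the scalar curvature has the form
\begin{equation}\label{Rform}
R_g=\partial\big(A(g)\partial g\big)+Q(g)(\partial g,\partial g),
\end{equation}
where $A$ and $Q$ are smooth functions of $g$. For an $L^\infty$ metric in $W^{1,2}_\loc$, this formula defines the \emph{distributional scalar curvature}
\[\langle R_g,\psi\rangle=\int\big(-A(g)\partial g\cdot\partial\psi+Q(g)(\partial g,\partial g)\psi\big)\,dx.\]
It is \emph{nonnegative} if, in each chart, $\langle R_g,\psi\rangle\ge0$ for all $0\le\psi\in C_c^\infty$.
\end{defin}

By mollification, the inequality then holds for all compactly supported $0\le\psi\in L^\infty\cap W^{1,2}$. So it makes no difference whether the volume density of $g$ is included, and this is the notion of nonnegativity used in \cite{LL}.

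\begin{defin}
For $1<q<n$, a compact set $S$ has \emph{zero $q$-capacity} if there are compactly supported Lipschitz functions $0\le\chi_j\le1$, equal to $1$ near $S$, with $\chi_j\to0$ in $W^{1,q}$.
\end{defin}

This holds whenever $\hh^{n-q}(S)<\infty$; see \cite[Section 5.1]{AH}.

\section{Proof of Theorem \ref{maintheorem}}\label{main}

We begin with an outline. As in \cite{MS,ST,LT}, we smooth $g$ by the Ricci--DeTurck flow $g(t)$. The flow preserves the mass, so it is enough to prove
\begin{equation}\label{goal}
R_{g(t)}\ge0\quad\text{for all small }t>0.
\end{equation}
The modulus of continuity gives $|R_{g(t)}|\le C\omega(\sqrt t)/t$. Lee and Tam \cite{LT} estimate the integral of the negative part of $R_{g(t)}$ at one small time and then control its growth. This sees $S$ at a single scale, and so leads to Minkowski dimension. We cover $S$ by balls of unrelated radii $r_i$, and hide the $i$th ball under a barrier until the time $r_i^2$. Removing the barrier at that time releases at most $Cr_i^{n-2}\omega(r_i)$ of negative curvature, and these amounts have a small sum.

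Up to and including Lemma \ref{integral}, $g$ may be any complete asymptotically flat continuous metric, with modulus $\omega$.

Take a finite atlas that includes the charts of the ends, a subordinate partition of unity $\psi_\ell$, and a standard mollifier $\varphi_\epsilon$. Let $g^\ell_\epsilon=g*\varphi_\epsilon$ in the $\ell$th chart, and let $g_\epsilon=\sum\psi_\ell g_\epsilon^\ell$. Then $g_\epsilon\to g$ uniformly, and in $C^2_\loc$ on any open set where $g$ is $C^2$. The $g_\epsilon$ have modulus $\omega$ and satisfy \eqref{AF}, uniformly in $\epsilon$. To see the bound on the scalar curvature, note that on an end
\begin{equation}\label{linear}
R_g=L(g-\delta)+O(|x|^{-2\sigma-2}),\qquad L(e):=e_{ij,ij}-e_{ii,jj},
\end{equation}
and $L$ commutes with convolution.

Fix a small $\epsilon_0>0$ depending only on $n$. Choose a smooth metric $h$, equal to $\delta$ far out on each end, such that $|g_\epsilon-h|\le\epsilon_0$ for all small $\epsilon$.

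\begin{notation}
In this section and the next, $\nabla$, norms, and balls refer to $h$ unless we say otherwise. The constants $C$ are independent of $\epsilon$ and $t$.
\end{notation}

The Ricci--DeTurck flow is the equation $\partial_tg=-2\Ric_g+\mathcal L_Xg$, where $X^k=g^{ij}(\Gamma(g)^k_{ij}-\Gamma(h)^k_{ij})$. With $\Box=\partial_t-g^{ij}\nabla_i\nabla_j$, it reads
\begin{equation}\label{flow}
\Box g=g^{-1}*g^{-1}*\nabla g*\nabla g+g^{-1}*g*\Rm_h .
\end{equation}
On functions, $\Box=\partial_t-\Delta_{g(t)}-X$, and we have
\begin{equation}\label{evolve}
\Box R=2|\Ric|_{g(t)}^2,\qquad \partial_t\,dV=(\operatorname{div}X-R)\,dV.
\end{equation}
We use the following result of W.-X.~Shi \cite{Shi} and M.~Simon \cite{Simon}; see also \cite[Theorem 2.1 and Proposition 2.2]{LT}.

\begin{thm}\label{simon}
There is $T>0$, independent of $\epsilon$, and a smooth solution $g_\epsilon(t)$ of \eqref{flow} on $M\times[0,T]$ with $g_\epsilon(0)=g_\epsilon$, such that $|g_\epsilon(t)-h|\le2\epsilon_0$ and $|\nabla^ig_\epsilon(t)|\le C_it^{-i/2}$ for all $i\ge1$. If $|\nabla g_\epsilon|+|\nabla^2g_\epsilon|\le D$ on a ball $B(x,2r)$, then $|\nabla g_\epsilon(t)|+|\nabla^2g_\epsilon(t)|\le C(h,D,r)$ on $B(x,r)\times[0,T]$.
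\end{thm}

Along a sequence $\epsilon\to0$, which we fix, these flows converge smoothly on compact subsets of $M\times(0,T]$ to a flow $g(t)$. We will shrink $T$ when convenient.

\begin{lem}\label{modulus}
There is a constant $\Lambda$ such that
\[|g_\epsilon(t)-g_\epsilon|\le\Lambda\omega(\sqrt t),\qquad |R_{g_\epsilon(t)}|\le\kappa(t):=\Lambda\,\frac{\omega(\sqrt t)}t .\]
The same bounds therefore hold for $g(t)-g$ and $R_{g(t)}$.
\end{lem}

\begin{proof}
Use $h$-normal coordinates about an arbitrary point, on a ball $B_{r_*}$ of fixed small radius, and assume that $T\le r_*^2$. The matrix $e(x,t)=g_\epsilon(x,t)-g_\epsilon(0,0)$ satisfies $|e|\le5\epsilon_0$, and \eqref{flow} becomes
\begin{equation}\label{local}
(\partial_t-g^{ij}\partial_i\partial_j)e=\big(F_0(g)*\partial g+F_1(x,g)\big)*\partial e+F_2(x,g).
\end{equation}
Here $g$ stands for $g_\epsilon(t)$, the $F_i$ are smooth with uniform bounds, and $F_0$ depends only on $n$. Since $\epsilon_0$ is small, the term $-2g^{ij}\partial_ie\cdot\partial_je$ absorbs the gradient terms in the equation for $|e|^2$. This leaves $(\partial_t-g^{ij}\partial_i\partial_j)|e|^2\le C$.

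Let $0<r\le\sqrt T$. Concavity gives $\omega(s)\le\omega(r)(1+s/r)$ and $\omega(r)/r\ge\omega(r_*)/r_*$. So for a large $C_1$ independent of $r$, the function
\[C_1\,\omega(r)^2\left(1+\frac{|x|^2+5nt}{r^2}\right)\]
is a supersolution of this inequality, and it dominates $|e|^2$ on the parabolic boundary of $B_{r_*}\times[0,T]$. Hence $|e|\le C\omega(r)$ on $B_r\times[0,r^2]$, which gives the first bound.

Now regard \eqref{local} as a linear system for $e$ on $B_r\times[r^2/2,r^2]$. After parabolic rescaling to unit size, its coefficients are bounded in $C^1$ by Theorem \ref{simon}, and its inhomogeneous term is $O(r^2)$ in $C^1$. The interior Schauder estimates give $r|\partial e|+r^2|\partial^2e|\le C(\omega(r)+r^2)\le C\omega(r)$ at $(0,r^2)$. This gives the second bound.
\end{proof}

The next lemma is of a known type \cite{MS,ST}. We include a proof under our hypotheses, using an averaged mass as in \cite{BG}.

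\begin{lem}\label{mass}
The metrics $g_\epsilon(t)$ and $g(t)$ satisfy \eqref{AF} uniformly in $\epsilon$ and $t$. On each end, $g(t)$ has the same mass as $g$.
\end{lem}

\begin{proof}
Work in a region $|x|\ge\rho_0$ where $h=\delta$, and put $e=g_\epsilon(t)-\delta$. For large $\rho_0$, Theorem \ref{simon} bounds $\partial e$ and $\partial^2e$ uniformly there. Differentiating \eqref{flow} and absorbing the highest derivatives, we find
\begin{gather*}
\Box|e|^2\le0,\qquad\Box|\partial e|^2\le C|\partial e|^2,\qquad \Box|\partial^2e|^2\le C|\partial^2e|^2+C|\partial e|^8,\\
|\Box R|\le C|\partial^2e|^2+C|\partial e|^4 .
\end{gather*}
Apply the maximum principle for bounded functions to $|e|^2$, $|\partial e|^2$, $|\partial^2e|^2$, and $\pm R$ in turn, with barriers $C\exp(Ct)|x|^{-b}$, where $b=2\sigma$, $2\sigma+2$, $2\sigma+4$, and $\tau$. This proves \eqref{AF}.

Let $\chi$ be a smooth radial cutoff equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$. Put $\chi_\rho=\chi(\cdot/\rho)$ and
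\[m_\rho(e)=-c_n\int(e_{ij,i}-e_{ii,j})\,\partial_j\chi_\rho\,dx .\]
This is an average of the mass integrals over radii in $[\rho,2\rho]$. Integration by parts shows that
\[|m_\rho(e)|\le C\rho^{n-2}\sup_{\rho\le|x|\le2\rho}|e|,\qquad m_\rho(\Delta e)=c_n\int L(e)\,\Delta\chi_\rho\,dx,\]
where $\Delta$ is Euclidean. We have $\partial_te=\Delta e+O(|x|^{-\tau})$ by \eqref{flow}, and $L(e)=O(|x|^{-\tau})$ by \eqref{linear}. Thus $|\frac d{dt}m_\rho(e)|\le C\rho^{n-2-\tau}$. Integrate in $t$, let $\epsilon\to0$, and then let $\rho\to\infty$.
\end{proof}

\begin{lem}\label{reduce}
If \eqref{goal} holds, then so do the conclusions of Theorem \ref{maintheorem}.
\end{lem}

\begin{proof}
By Lemma \ref{mass} and the smooth theorem, the masses of $g$ are nonnegative. If one of them is zero, there are isometries $(M,g(t))\to\rr^n$ sending a fixed point to the origin. By Lemma \ref{modulus}, their bi-Lipschitz constants with respect to $g$ tend to $1$ as $t\to0$. The Arzel\`a--Ascoli theorem, applied to these maps and their inverses, yields an isometry.
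\end{proof}

We need one more general fact. Its last assertion is a version of \cite[Lemma 3.1]{LT}.

\begin{lem}\label{integral}
Along one of these flows, on a time interval $[t_1,t_2]$, let $z$ be $C^2$ in space and $C^1$ in time. Suppose that $z\le0$ outside a fixed compact set, and that $\Box z\le0$ wherever $z>0$. Let $\Phi(s,t)$ be $C^1$, zero for $s\le0$, and convex in $s$ for $s\le\sup z(\cdot,t)$. Then
\begin{equation}\label{convex}
\frac d{dt}\int\Phi(z,t)\,dV\le\int(\Phi_t-R\,\Phi)\,dV .
\end{equation}
In particular, with $z_+=\max(z,0)$,
\begin{equation}\label{gronwall}
\int z_+\,dV\Big|_{t_2}\le\exp\left(\int_{t_1}^{t_2}\kappa\right)\int z_+\,dV\Big|_{t_1}.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{evolve}, the left side of \eqref{convex} equals
\[\int\big(\Phi_t-R\,\Phi+\Phi_s\,\Box z+\Phi_s\,\Delta_{g(t)}z\big)\,dV .\]
The third term is nonpositive. If $\beta$ is smooth, nondecreasing, and zero on $(-\infty,0]$, then $\int\beta(z)\Delta_{g(t)} z\,dV\le0$ by integration by parts. On the range of $z$, the function $\Phi_s(\cdot,t)$ is a uniform limit of such $\beta$, so \eqref{convex} follows. For \eqref{gronwall}, take $\Phi$ independent of $t$, use $-R\le\kappa$, integrate, and let $\Phi$ tend to $s_+$.
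\end{proof}

From now on we assume the hypotheses of Theorem \ref{maintheorem}. Fix $\eta>0$. By Lemma \ref{mass}, there is a compact set $K$ outside of which $R_{g(t)}>-\eta$ for all $t$. Constants may now depend on $K$.

\begin{lem}\label{initial}
If $U$ is an open set containing $S$, then $R_{g(t)}>-\eta$ on $M\smallsetminus U$ for all sufficiently small $t$.
\end{lem}

\begin{proof}
Choose $r$ small compared with $r_*$ and with the distance from $K\smallsetminus U$ to $S$. Let $x_0\in K\smallsetminus U$. By Theorem \ref{simon}, $R_{g_\epsilon(t)}\ge-C$ on $B(x_0,r)\times[0,T]$. Also $R_{g_\epsilon}\ge-o(1)$ on $B(x_0,r)$ as $\epsilon\to0$. Since $\Box R\ge0$, the maximum principle gives
\[R_{g_\epsilon(t)}\ge-o(1)-C'\big(\dist(\cdot,x_0)^2+C''t\big)\]
on this cylinder, with constants that depend on $U$ but not on $x_0$. Hence $R_{g(t)}(x_0)\ge-C'C''t$.
\end{proof}

Next we construct the barriers. A barrier only has to be a supersolution where it lies below the a priori bound $\kappa$.

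\begin{lem}\label{barrier}
For $x_0\in M$ and $0<r<\frac12\sqrt T$, there is a positive function $b$ on $M\times(0,r^2]$, smooth in space and $C^1$ in time, such that
\begin{enumerate}
\item $b\ge\kappa$ on $B(x_0,r)\times(0,r^2]$;
\item $\Box b\ge0$ wherever $b<\kappa$;
\item $\int_Kb(\cdot,r^2)\,dV\le Cr^{n-2}\omega(r)$, with $C$ independent of $x_0$ and $r$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\varrho=\zeta(\dist(\cdot,x_0))$, where $\zeta$ is a fixed smooth nondecreasing function with $\zeta(s)=s$ for $s\le r_*/2$ and $\zeta$ constant for $s\ge r_*$. The function $d=\sqrt{\varrho^2+r^2}-2r$ is smooth and is negative on $B(x_0,r)$. It satisfies $|\nabla d|\le C$ and $|\nabla^2d|\le C/r$. Set
\[b=\kappa(t)\exp\left(2C_0-\frac d{\sqrt t}\right).\]
Since $\kappa'/\kappa\ge-1/t$ and $\sqrt t\le r$, we can choose $C_0>0$, independently of $x_0$ and $r$, so that
\[\frac{\Box b}b=\frac{\kappa'}\kappa+\frac d{2t^{3/2}}+\frac{g^{ij}\nabla_i\nabla_jd}{\sqrt t}-\frac{g^{ij}\nabla_id\,\nabla_jd}t\ge\frac1t\left(\frac d{2\sqrt t}-C_0\right).\]
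The right side is positive exactly where $b<\kappa$. This proves (2), and (1) is clear. Finally, $b(\cdot,r^2)\le C\kappa(r^2)\exp(-\varrho/r)$, and the integral of $\exp(-\varrho/r)$ over $K$ is at most $Cr^n$.
\end{proof}

Cover $S$ by finitely many small open balls $B(x_i,r_i)$, with barriers $b_i$, and define
\[z(\cdot,t)=-R_{g(t)}-\eta-\sum_{i:\,r_i^2\ge t}b_i(\cdot,t),\qquad Z(t)=\int z_+\,dV_{g(t)} .\]
Note that $z<0$ outside $K$. For small $t$ we have $Z(t)=0$, by Lemma \ref{barrier}(1) inside the balls and Lemma \ref{initial} outside them. At a point where $z>0$, each $b_i$ in the sum is less than $-R_{g(t)}\le\kappa$, and so $\Box z\le0$ there. Thus \eqref{gronwall} applies on every interval that contains none of the times $r_i^2$. At the time $r_i^2$, removing $b_i$ increases $Z$ by at most $Cr_i^{n-2}\omega(r_i)$. For $t>\max r_i^2$ no barriers remain, and we obtain
\begin{equation}\label{key}
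\int(-R_{g(t)}-\eta)_+\,dV\le C\sum_ir_i^{n-2}\,\omega(r_i)\exp\left(2\Lambda\int_{r_i}^{\sqrt T}\omega(s)\frac{ds}s\right),
\end{equation}
where $C$ does not depend on the cover.

In case (a) the exponential factor is bounded. In case (b), choose $\gamma>0$ with $\hh^{n-2-\gamma}(S)=0$. Since $\omega(s)\to0$ as $s\to0$, the exponential factor is at most $C_\gamma r_i^{-\gamma}$. In either case, the right side of \eqref{key} can be made arbitrarily small by the choice of cover. Hence $R_{g(t)}\ge-\eta$ for all $t\in(0,T]$. As $\eta$ was arbitrary, we have \eqref{goal}, and Lemma \ref{reduce} finishes the proof. \qed

\section{Proof of Theorem \ref{w1p}}\label{sobolev}

We use the same flows, and again the task is to prove \eqref{goal}. This time the negative part of $R_{g_\epsilon}$ tends to zero in $L^{p/2}$, but at no particular rate. Unless $\omega$ is Dini, we therefore cannot afford the exponential factor in \eqref{gronwall}. We will remove that factor by letting $\Phi$ depend on time.

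First, the statement about capacity follows from the distributional one.

\begin{lem}\label{capacity}
Let $g$ be an $L^\infty$ metric in $W^{1,p}_\loc$, $2\le p<\infty$, that is $C^2_\loc$ away from a compact set $S$ of zero $\frac p{p-1}$-capacity. If $R_g\ge0$ (respectively, $R_g=0$) away from $S$, then the same holds distributionally on $M$.
\end{lem}

\begin{proof}
Take $\chi_j$ as in the definition of zero capacity. For a test function $\psi$, H\"older's inequality and dominated convergence give $\langle R_g,\chi_j\psi\rangle\to0$. So $\langle R_g,\psi\rangle=\lim\langle R_g,(1-\chi_j)\psi\rangle$, and $(1-\chi_j)\psi$ vanishes near $S$.
\end{proof}

The next lemma is a Friedrichs commutator estimate. For $p=n$, this argument is used in \cite{Haf}.

\begin{lem}\label{convolve}
Let $g\in C^0\cap W^{1,p}_\loc$, $2\le p<\infty$, have nonnegative distributional scalar curvature. Then $(-R_{g_\epsilon})_+\to0$ in $L^{p/2}_\loc$.
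\end{lem}

\begin{proof}
All norms are taken over compact subsets of charts. The standard properties of mollification give $g^\ell_\epsilon\to g$ uniformly and in $W^{1,p}$, and
\[\|g_\epsilon^\ell-g\|_{L^p}=O(\epsilon),\qquad\|\partial^2g^\ell_\epsilon\|_{L^p}=o(\epsilon^{-1}).\]
These properties survive a change of chart. Therefore
\[\big(A(g_\epsilon)-A(g^\ell_\epsilon)\big)\partial^2g^\ell_\epsilon\to0\quad\text{in }L^{p/2}.\]
Since $\sum\psi_\ell=1$, we also have $\partial^2g_\epsilon-\sum\psi_\ell\,\partial^2g^\ell_\epsilon\to0$ in $L^p$. The terms of $R_{g_\epsilon}$ and $R_{g^\ell_\epsilon}$ that are quadratic in first derivatives have a common limit in $L^{p/2}$. Thus $R_{g_\epsilon}-\sum\psi_\ell R_{g^\ell_\epsilon}\to0$ in $L^{p/2}$.

In the $\ell$th chart we have $R_g*\varphi_\epsilon\ge0$, so it suffices to show that $R_{g_\epsilon^\ell}-R_g*\varphi_\epsilon\to0$ in $L^{p/2}$. This is clear for the quadratic term of \eqref{Rform}. For the other term, put $a=A(g)$ and $a_\epsilon=A(g^\ell_\epsilon)$, and consider
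\begin{align*}
T_\epsilon f&=\partial\big[a_\epsilon\,(f*\varphi_\epsilon)-(af)*\varphi_\epsilon\big]\\
&=\partial a_\epsilon\,(f*\varphi_\epsilon)+\int\big(a_\epsilon-a(\cdot-y)\big)f(\cdot-y)\,\partial\varphi_\epsilon(y)\,dy .
\end{align*}
We have $\|a_\epsilon-a(\cdot-y)\|_{L^p}\le C\epsilon$ for $|y|\le\epsilon$, and $\|\partial\varphi_\epsilon\|_{L^1}\le C/\epsilon$. So the operators $T_\epsilon\colon L^p\to L^{p/2}$ are uniformly bounded. If $f$ is smooth, both terms in the bracket converge to $af$ in $W^{1,p}$, and $T_\epsilon f\to0$. By density the same holds for $f=\partial g$.
\end{proof}

Now let $q=p/2>1$, and define
\[\Phi(s,t)=s_+^{\,q}\exp(-ts).\]
For $s>0$ we have
\[\Phi_t=-s\Phi,\qquad\Phi_{ss}=s^{q-2}\exp(-ts)\big(q(q-1)-2q\,ts+t^2s^2\big),\]
so $\Phi$ is convex in $s$ as long as $ts\le\frac{q-1}2$. Because $g$ is continuous, $t\kappa(t)\to0$ as $t\to0$. We may therefore shrink $T$ so that $t\kappa(t)\le\frac{q-1}2$ on $(0,T]$.

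Fix $\eta>0$ and let $z=-R_{g_\epsilon(t)}-\eta$. Then $\Box z\le0$ and $z\le\kappa$, and by Lemma \ref{mass}, $z<0$ outside a compact set $K$ independent of $\epsilon$ and $t$. So \eqref{convex} applies, and its integrand is $\Phi_t-R\,\Phi=(-z-R)\Phi=\eta\,\Phi$. Hence
\[\int\Phi(z,t)\,dV_{g_\epsilon(t)}\le\exp(\eta T)\int_K(-R_{g_\epsilon})_+^{\,q}\,dV_{g_\epsilon}.\]
The right side tends to zero by Lemma \ref{convolve}. Thus $R_{g(t)}\ge-\eta$ for every $\eta>0$, which is \eqref{goal}.

If $p=2$ and $\omega$ is Dini, then $\int_0^T\kappa<\infty$, and the same conclusion follows from \eqref{gronwall} with $t_1=0$. In both cases Lemma \ref{reduce} completes the proof. \qed

\section{Proof of Theorem \ref{examples}}\label{sharp}

For a finite nonzero measure $\mu$ with compact support in $\rr^n$, let $U^\mu(x)=\int|x-y|^{2-n}\,d\mu(y)$. All four examples begin with a metric
\begin{equation}\label{conformal}
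u^{\frac4{n-2}}\delta,\qquad u=1-U^\mu .
\end{equation}
Away from the support of $\mu$, it is smooth and scalar-flat wherever $u>0$. Its mass is $-2\mu(\rr^n)<0$. In (a) and (b) we keep $u$ bounded away from zero. In (c) and (d) we let $u$ vanish on a Cantor set $E$. The metric then shrinks $E$, and a change of coordinates exhibits it as a nondegenerate metric whose singular set is smaller than $E$.

For (a), Frostman's lemma gives a nonzero measure $\mu$ on $S$ such that $\mu(B(x,r))\le r^{n-2+\alpha}$ for all balls. If $|x-x'|=r$, then
\[|U^\mu(x)-U^\mu(x')|\le C\int_0^{3r}s^{\alpha-1}\,ds+Cr\int_r^\infty s^{\alpha-2}\,ds\le Cr^\alpha .\]
Scale $\mu$ so that $U^\mu\le\frac12$, and use \eqref{conformal}.

For (b), the dual description of capacity \cite[Theorem 2.2.7]{AH} gives a nonzero measure $\mu$ on $S$ with $\int|\cdot-y|^{1-n}\,d\mu(y)\in L^p_\loc$. This function also lies in $L^2(\rr^n)$, so $\int U^\mu d\mu<\infty$. By Egorov's theorem, after restricting $\mu$ to a compact set of positive measure, we have $\int_{|x-y|<r}|x-y|^{2-n}\,d\mu(y)\to0$ as $r\to0$, uniformly for $x$ in the support. The convergence is then uniform on $\rr^n$, because a point $x'$ of the support nearest to $x$ satisfies $|x'-y|\le2|x-y|$ for all $y$ in the support. So $U^\mu\in C^0\cap W^{1,p}_\loc$, and we finish as in (a).

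For (c) and (d) we recall some potential theory \cite{Landkof}. A nonpolar compact set $K$ carries an equilibrium measure $\nu_K$, of total mass $\cp K$. It satisfies $U^{\nu_K}\le1$ everywhere, and $U^{\nu_K}=1$ on $K$ outside a polar set. Measures of finite energy do not charge polar sets, and polar sets of boundary points may be ignored in the maximum principle for bounded subharmonic functions. If $\mu$ is a probability measure on $K$ whose potential is bounded on $K$, then $K$ is nonpolar and $\int U^\mu d\nu_K=\int U^{\nu_K}d\mu=1$. Consequently
\begin{equation}\label{capbound}
\inf_KU^\mu\le\frac1{\cp K}\le\sup_KU^\mu .
\end{equation}

We now define the Cantor sets. Fix $0<\lambda<10^{-3}$ and points $a_1,\dots,a_N$, $N\ge2$, with $|a_i|\le\frac18$ and mutual distances at least $20\lambda$. Fix radii $r_k$ with $r_0=1$ and $\lambda\le r_{k+1}/r_k\le2\lambda$. For a word $w$ of length $|w|=k$ in the letters $1,\dots,N$, define closed balls by
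\[x_\emptyset=0,\qquad x_{wi}=x_w+r_ka_i,\qquad B_w=\overline B(x_w,r_k).\]
Below, $k$ always denotes the length of $w$. We have $B_{wi}\subset\frac14B_w$, and the concentric balls $4B_w$ of a given generation are disjoint. Set
\[E=\bigcap_k\bigcup_{|w|=k}B_w,\qquad E_w=E\cap B_w,\qquad P_w=B_w\smallsetminus\bigcup_i\operatorname{int}B_{wi}.\]
The set $E$ is Lebesgue null and has connected complement. Each $P_w$ is at distance at least $\lambda r_k/2$ from $E$, and any two of its points are joined within it by a path of length at most $Cr_k$. Let $\mu$ be the probability measure on $E$ with $\mu(E_w)=N^{-k}$.

In both examples $E$ will be nonpolar. Put $\nu=\nu_E$ and $u=1-U^\nu$. The function $u$ is nonnegative and subharmonic on $\rr^n$, positive and harmonic off $E$, and zero on $E$ outside a polar set. Let
\[u_w=\max_{B_w}u=\max_{\partial B_w}u,\qquad\rho_w=r_k\left(\frac{u_w}{u_\emptyset}\right)^{\frac2{n-2}}.\]
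The change of coordinates is a variant of the familiar quasiconformal map between two Cantor sets \cite{GV}, with contraction ratios dictated by $u$.

\begin{lem}\label{straighten}
There is a homeomorphism $\Psi$ of $\rr^n$, equal to the identity outside $B_\emptyset$ and a diffeomorphism off $E$, that maps each $B_w$ onto a ball of radius $\rho_w$. Off $S=\Psi(E)$, the metric $g=\Psi_*(u^{4/(n-2)}\delta)$ satisfies $C^{-1}\delta\le g\le C\delta$. Moreover, if $r_k|\partial u|\le\theta u_w$ on $P_w$, then
\begin{equation}\label{close}
\big|g-u_\emptyset^{4/(n-2)}\delta\big|+\rho_w|\partial g|\le C\theta\quad\text{on }\Psi(P_w).
\end{equation}
The constants do not depend on $w$ or $\theta$.
\end{lem}

\begin{proof}
Harnack's inequality gives $C^{-1}u_w\le u\le u_w$ on $P_w$. So the numbers $s_{wi}=\frac2{n-2}\log(u_{wi}/u_w)$ lie in a fixed interval $[-C,0]$. Fix a smooth vector field $Y$ with $Y(y)=y$ for $|y|\le3\lambda$ and $Y(y)=0$ for $|y|\ge4\lambda$. Let $G_w$ be the diffeomorphism given, in the coordinate $y=(x-x_w)/r_k$, by the time-one flow of $\sum_is_{wi}Y(y-a_i)$. It is the identity outside $\frac12B_w$. Near $B_{wi}$ it is the dilation about $x_{wi}$ with ratio $\exp(s_{wi})$.

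Let $\Psi_0$ be the identity. Let $\Psi_{k+1}=\Psi_k\circ G_w$ on each $B_w$ of generation $k$, and let $\Psi_{k+1}=\Psi_k$ elsewhere. By induction, $\Psi_k$ is a diffeomorphism that acts near $B_w$ as a dilation of ratio $\rho_w/r_k$ followed by a translation. For $l\ge k$ we have $\Psi_l(B_w)=\Psi_k(B_w)$, and $\Psi_l=\Psi_k$ outside the balls of generation $k$. Since $\rho_w\le r_k\to0$, both $\Psi_k$ and $\Psi_k^{-1}$ converge uniformly. The limit $\Psi$ has the stated mapping properties.

Near $P_w$ we have $D\Psi=(\rho_w/r_k)DG_w$. Hence, for $x\in P_w$,
\[g(\Psi(x))=\left(u_\emptyset\,\frac{u(x)}{u_w}\right)^{\frac4{n-2}}\big(DG_w(x)\,DG_w(x)^T\big)^{-1}.\]
This is bounded above and below. If $r_k|\partial u|\le\theta u_w$ on $P_w$, then $|u/u_w-1|\le C\theta$ there, so $|s_{wi}|\le C\theta$. It follows that $|DG_w-I|+r_k|D^2G_w|\le C\theta$, and the formula gives \eqref{close}.
\end{proof}

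The metric $g$ is smooth and scalar-flat off $S$, and its mass is $-2\cp E<0$. To make $S$ small, we need $u_w$ to decay. For this we use the basic step in the proof of Wiener's criterion.

\begin{lem}\label{wiener}
Let $B$ be a closed ball of radius $r$, and let $K\subset E\cap\frac14B$ be compact and nonpolar. Then
\[\max_{\frac14B}u\le\left(1-\tfrac12r^{2-n}\cp K\right)\max_Bu .\]
\end{lem}

\begin{proof}
Normalize so that $r=1$ and $\max_Bu=1$. The function $u+U^{\nu_K}$ is bounded and subharmonic in $\operatorname{int}B\smallsetminus K$. Since $u$ is upper semicontinuous, this sum has upper limit at most $1$ at all points of $K$ outside a polar set. On $\partial B$ it is at most $1+(4/3)^{n-2}\cp K$. The latter bound therefore holds on $B\smallsetminus K$, and by averaging over small balls it holds on $K$ too. On $\frac14B$ we have $U^{\nu_K}\ge2^{n-2}\cp K$, and $2^{n-2}-(4/3)^{n-2}\ge\frac12$.
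\end{proof}

\begin{proof}[Proof of (d)]
Let $r_k=\lambda^k$, and let the $a_i$ form a maximal $20\lambda$-separated subset of the sphere $|x|=\frac18$. In this proof $c$ and $C$ depend only on $n$, and $\lambda$ is small. We have $c\lambda^{1-n}\le N\le C\lambda^{1-n}$. For $s\ge\lambda$, a ball of radius $s$ contains at most $C(s/\lambda)^{n-1}$ of the $a_i$. Summing over dyadic $s$ gives $\frac1N\sum_{l\ne i}|a_l-a_i|^{2-n}\le C$. The sets $E_{wi}$ and $E_{wl}$ are at distance at least $\frac12r_k|a_i-a_l|$. So on $E$,
\[U^\mu\le C\sum_{k\ge0}(N\lambda^{n-2})^{-k}\le C .\]
By \eqref{capbound} and self-similarity, $\cp E_w\ge cr_k^{n-2}$.

We claim that
\begin{equation}\label{drop}
u_{wi}\le C\lambda\,u_w\quad\text{for all }w\text{ and }i.
\end{equation}
Rescale so that $B_w$ is the unit ball and $u_w=1$. All of the $B_{wi}$ lie in the ball $|x|\le b:=\frac18+\lambda$. Let $u_*$ be the maximum of $u$ on this ball, attained at a point $y$ with $|y|=b$. Comparison with a radial harmonic function on the annulus $b<|x|<1$ gives
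\[u(x)\le u_*+C(|x|-b)_+\quad\text{for }|x|\le1.\]
By maximality, some $a_l$ is within $21\lambda$ of $y$. Apply Lemma \ref{wiener} with $B=\overline B(a_l,100\lambda)$ and $K=E_{wl}$. It gives
\[u_*=u(y)\le(1-c)(u_*+C\lambda).\]
Thus $u_*\le C\lambda$, which proves \eqref{drop}.

It follows that $\rho_w\le(C\lambda^{n/(n-2)})^k$. For each $k$, the set $S$ is covered by $N^k\le(C\lambda^{1-n})^k$ balls of this radius. Its upper Minkowski dimension is therefore at most
\[\frac{(n-1)\log\frac1\lambda+C}{\frac n{n-2}\log\frac1\lambda-C}.\]
As $\lambda\to0$, this tends to $\frac{(n-1)(n-2)}n=n-3+\frac2n$. For each fixed $\lambda$, Lemma \ref{straighten} shows that $g$ is an $L^\infty$ metric.
\end{proof}

\begin{proof}[Proof of (c)]
Let $\lambda=N^{-1/(n-2)}$. Since $N\lambda^n=\lambda^2$, we can fix a large $N$ for which suitable points $a_i$ exist. For parameters $\gamma\ge1$ and $k_0\ge2(\gamma+1)$, set
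\[r_k=\lambda^k\left(1+\frac k{k_0}\right)^{\frac{\gamma+1}{n-2}},\qquad\theta_k=\frac\gamma{k+k_0}.\]
Then $\lambda\le r_{k+1}/r_k\le2\lambda$. Until $\gamma$ and $k_0$ are chosen, all constants are independent of them, and $\approx$ means comparability up to such constants. We will take $\theta_0$ to be small.

On $E_w$, the potential of the probability measure $N^k\mu|_{E_w}$ is comparable to
\[N^k\sum_{j\ge k}N^{-j}r_j^{2-n}=r_k^{2-n}\sum_{j\ge k}\left(\frac{k+k_0}{j+k_0}\right)^{\gamma+1}\approx\frac{r_k^{2-n}}{\theta_k}.\]
So $\cp E_w\approx\theta_kr_k^{n-2}$ by \eqref{capbound}. Lemma \ref{wiener} gives $u_{wi}\le(1-c_1\theta_k)u_w$ for some $c_1\in(0,1)$, and hence
\begin{equation}\label{decay}
u_w\le(1+k/k_0)^{-c_1\gamma}.
\end{equation}

Next we show that
\begin{equation}\label{charge}
\nu(E_w)\approx\theta_k\,r_k^{n-2}\,u_w .
\end{equation}
Let $\nu_w=\nu|_{E_w}$. The function $H=u+U^{\nu_w}$ is positive and harmonic inside $4B_w$, so $H\approx H(x_w)$ on $B_w$. On $E_w$ it equals $U^{\nu_w}$ outside a polar set. Thus
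\[\nu(E_w)=\int U^{\nu_{E_w}}\,d\nu_w=\int H\,d\nu_{E_w}\approx H(x_w)\,\theta_k\,r_k^{n-2}.\]
In particular, $0\le H-u\le C\theta_kH(x_w)$ on $\partial B_w$. For small $\theta_0$ this gives $u_w\approx H(x_w)$, and \eqref{charge} follows.

We now prove by induction on $k$ that
\begin{equation}\label{gradient}
r_k|\partial u|\le C\theta_ku_w\ \text{ on }P_w,\qquad u_{wi}\ge\tfrac12u_w .
\end{equation}
Let $w_j$ be the initial segment of $w$ of length $j$. For $j<k$, the set $E_{w_j}\smallsetminus E_{w_{j+1}}$ is at distance at least $\lambda r_j$ from $P_w$. We have $u_{w_j}\le2^{k-j}u_w$ by the inductive hypothesis, and $\theta_j\le2^{k-j}\theta_k$. So \eqref{charge} gives, on $P_w$,
\[r_k|\partial u|\le Cr_k\sum_{j\le k}\frac{\nu(E_{w_j})}{r_j^{n-1}}\le C\sum_{j\le k}\frac{r_k}{r_j}\,\theta_ju_{w_j}\le C\theta_ku_w\sum_{j\le k}(8\lambda)^{k-j}.\]
This is the first inequality in \eqref{gradient}, with a constant independent of $k$. Integrating it along paths in $P_w$ gives the second when $\theta_0$ is small.

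Choose $\gamma=3/c_1$, and then choose $k_0$ large enough for the steps above. Constants may now depend on both. By \eqref{charge} and \eqref{decay},
\[\sum_{|w|=k}\rho_w^{n-2}=u_\emptyset^{-2}\sum_{|w|=k}r_k^{n-2}u_w^2\le\frac C{\theta_k}\sum_{|w|=k}\nu(E_w)\,u_w\le\frac C{(k+1)^2}.\]
Therefore $\hh^{n-2}(S)=0$.

Define $g=u_\emptyset^{4/(n-2)}\delta$ on $S$, and let $k\ge1$. By \eqref{close} and \eqref{gradient}, $g$ is within $C/k$ of this constant matrix on all of the balls $\Psi(B_w)$ of generation $k$. Outside these balls $|\partial g|\le C^k$, because $\rho_v\ge(\lambda/4)^{|v|}$ for every word $v$. Splitting a segment at the first and last points where it meets the balls, we obtain
\[|g(x)-g(y)|\le C^k|x-y|+C/k .\]
Taking $k$ to be a small multiple of $\log(1/|x-y|)$ gives the stated modulus of continuity.

Finally, \eqref{close} gives
\[\int_{B_\emptyset\smallsetminus S}|\partial g|^2\,dx\le C\sum_w\rho_w^{n-2}<\infty .\]
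Almost every line parallel to a coordinate axis misses $S$, so $g\in W^{1,2}_\loc$. Since $S$ has zero $2$-capacity, Lemma \ref{capacity} shows that the distributional scalar curvature of $g$ vanishes.
\end{proof}

\end{document}
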